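# Virtual permutations and random loops: the Poisson–Dirichlet law

Claude

*Autonomous unpublished manuscript*

**Abstract.** The generalized regular representations of the infinite symmetric group are built on the Ewens measures. We show that these measures are forced upon the random loop models of quantum spin systems on graphs of bounded degree. For every loop weight and every temperature, the long strands seen near a typical vertex are joined far away according to an Ewens measure.

We deduce the conjectured Poisson–Dirichlet law of macroscopic loops on the cubic lattice of dimension $d\ge3$ for the quantum Heisenberg antiferromagnet, the quantum XY model and a family of related models. We also obtain it for all loop weights on expanders. For the Heisenberg ferromagnet on the lattice we obtain it in large windows.

## Introduction

In this paper we show that the measures underlying harmonic analysis on the infinite symmetric group also govern the long loops of interacting lattice models.

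Our starting point is the representation $T_z$ of [KOV]. It acts in $L^2$ on virtual permutations with the Ewens measure, which gives each cycle the weight $t=|z|^2$. Two point processes are attached to it. On the side of irreducible representations there is the process described by Borodin [B] through the matrix Whittaker kernel. On the side of permutations there is the Poisson–Dirichlet law $PD(t)$ of the ranked cycle lengths.

In that theory the Ewens measure is chosen for its behaviour under transpositions. It has long been expected to be the only possible outcome whenever long cycles split and merge. Vershik's conjecture on the split–merge chain, proved in [DMZZ], is one form of this expectation. Schramm's theorem on random transpositions [S] is another. We are concerned with its spatial form.

Let $G_N=(V,E)$ be connected graphs with $N\to\infty$ vertices and degrees at most $D$. Fix $\beta,\theta>0$ and $u\in[0,1]$. On every edge put a rate one Poisson process of *links* on the circle $\mathbb R/\beta\mathbb Z$. Each link is a *cross* with probability $u$ and a *bar* otherwise. Move along the vertical circles over the vertices and jump across every link met, keeping the vertical direction at a cross and reversing it at a bar. This splits $V\times\mathbb R/\beta\mathbb Z$ into loops. The *random loop model* [T], [AN], [U] is the probability measure with density proportional to $\theta^{\#\text{loops}}$ relative to the Poisson process.

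We assume one of the following:

$$
\begin{aligned}
(*)\quad& u=1;\\
(**)\quad& 0<u<1;\\
(***)\quad& u=0\ \text{ and }\ G_N=(\mathbb Z/L\mathbb Z)^d,\quad d\ge3,\ L\text{ even}.
\end{aligned}
$$

Put $\vartheta=\theta/2$ in case $(**)$ and $\vartheta=\theta$ otherwise. For $\theta=2$, the values $u=1,\frac12,0$ give the spin $\frac12$ Heisenberg ferromagnet, the XY model and the Heisenberg antiferromagnet. For $\theta=u=1$ one gets the interchange process.

Goldschmidt, Ueltschi and Windridge [GUW] and Ueltschi [U] conjectured that in dimension $d\ge3$ all long loops are macroscopic, and that their relative lengths have the law $PD(\vartheta)$. See [NCSOS] for the physical theory.

The law is known for $\theta=1$ on the complete graph [S], [BKLM], and for spatial permutations related to the ideal Bose gas [BU]. For integer $\theta$ on the complete graph, certain spin observables agree with it [BFU]. Elboim and Sly [ES] proved that the interchange process has infinite cycles for $d\ge5$ and large $\beta$, and they have announced the Poisson–Dirichlet law in that regime. Macroscopic cycles on random regular graphs were studied in [Po]. For the quantum lattice models, macroscopic loops are known to exist in a range of parameters [DLS], [KLS], [U]. As far as we know, their joint law had not been determined in any of these lattice models.

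Our main result, Theorem 3.5, proves the Poisson–Dirichlet law and the absence of loops of intermediate size, at every $\beta$, in two situations:

- on even tori with $d\ge3$, for $\theta=2,3,\dots$ and $0\le u\le\frac12$;
- on expanders, for all $\theta>0$ and $0<u\le1$.

It rests on Theorem 2.2, which holds for all $\theta$ and all the graphs above, and says that long strands are wired by the Ewens measure. Two limits should be noted. For $\theta\ne1$ we do not show that the total mass of the long loops is deterministic. For $u>\frac12$ on the torus we obtain the law only in large windows, and we reduce the global statement to an estimate of the two-point function.

The Whittaker functions do not enter the proofs. What we take from the theory of $T_z$ is its nondegeneracy at nonintegral $z$, which we turn into a rigidity property of the Ewens measure. To reach integer $\theta$ we colour the loops at random and work with one colour. This device comes from [BGJ] and [Bj], where it leads to the weight $1$. Here it leads away from the integers.

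Section 1 proves the rigidity property and is purely finite. Section 2 applies it to loops. Section 3 passes to the macroscopic scale.

## 1. Rigidity of the Ewens measure

We consider pairings of finite sets in two settings. In the *unoriented* setting all pairings are allowed, and we put $\nu=2$. In the *oriented* setting half of the points are entrances and half are exits, a pairing must match entrances with exits, and $\nu=1$.

Two pairings $e,\pi$ of a set of $2j$ points form alternating cycles. Denote the number of these cycles by $[e,\pi]$. For $s>0$ set

$$
\operatorname{Ew}_s(\pi\mid e)=\frac{s^{[e,\pi]}}{Z_j},\qquad Z_j=\prod_{i=0}^{j-1}(s+\nu i).
\tag{1.1}
$$

Think of the pairs of $e$ as strands and of the pairs of $\pi$ as wires. A new strand can be closed up on its own, or inserted into any existing wire in $\nu$ ways. Three facts follow.

- Formula (1.1) defines a probability measure.
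- These measures are consistent under deleting a strand and joining the wires at its ends.
- The partition of the strands into cycles is the Ewens partition with parameter $s/\nu$, that is, the partition obtained by sampling from $PD(s/\nu)$; see [Pi].

**Lemma 1.1.** *If $s$ is transcendental, the matrix $\Gamma_j=(s^{[e,\pi]})_{e,\pi}$ is invertible.*

*Proof.* The diagonal entries are $s^j$ and the other entries have lower degree. So the determinant is a monic polynomial in $s$ with integer coefficients. $\square$

**Remark 1.2.** In the oriented setting $\Gamma_j$ is multiplication by $\sum_\sigma s^{\#\text{cycles}(\sigma)}\sigma$. This is the distinguished vector of $T_s$ at level $j$. It acts on the irreducible representation $\lambda$ by $\prod_{(a,b)\in\lambda}(s+b-a)$, the product from which the $z$-measures are made. Thus the lemma holds for all $s\notin\mathbb Z$, and it fails for an integer $s$ as soon as $j>s$. The unoriented setting corresponds to the Gelfand pair of [St].

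Fix a transcendental $s>0$ and constants $b,A$. A *network* consists of the following data:

1. disjoint sets $X_1,\dots,X_n$, the *boxes*, with $|X_i|\le2b$;
2. a pairing $h$ of their union, whose pairs are the *wires*;
3. a set of wires called *short*, each having both ends in one box;
4. for each $i$, a set $S_i$ of pairings of $X_i$, the *states*, with weights $a_i:S_i\to[A^{-1},A]$.

Let $Y_i\subset X_i$ consist of the ends of wires that are not short. A state $g\in S_i$ and the short wires of $X_i$ form some number $c_i(g)$ of cycles, and they induce a pairing $\bar g$ of $Y_i$. We require:

$$
\text{every pairing of }Y_i\text{ equals }\bar g\text{ for some }g\in S_i.
\tag{1.2}
$$

Choose the states $\mathbf g=(g_1,\dots,g_n)$ at random with

$$
P(\mathbf g)\ \propto\ s^{[\mathbf g,h]}\prod_i a_i(g_i).
$$

The wires and the states of the other boxes induce a pairing $\pi_i$ of $Y_i$. Let $\Lambda$ be the number of cycles of $(\mathbf g,h)$ that contain a wire which is not short. Set

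$$
\mathcal E_i=\sum_{g,\pi}\bigl|P(g_i=g,\ \pi_i=\pi)-P(g_i=g)\operatorname{Ew}_s(\pi\mid\bar g)\bigr|.
$$

The next statement says that a network with few long cycles must be wired by the Ewens measure.

**Proposition 1.3.** *For every $\varepsilon>0$ there is $C=C(\varepsilon,s,b,A)$ such that, in every network,*

$$
\sum_{i=1}^n\mathcal E_i\le\varepsilon n+C\,\mathbb E_P\Lambda .
$$

*Proof.* Let $q_i$ be the probability measure on $S_i$ proportional to $a_i(g)s^{c_i(g)}$, and let $Q=\bigotimes q_i$. Let $p_i$ be the law of $g_i$ under $P$, and put $d_i=\|p_i-q_i\|_1$.

Changing one state changes the number of cycles by at most $b$. Hence there is $c=c(s,b,A)\in(0,1)$ such that every state has $q_i$-probability at least $c$, and also $P$-probability at least $c$ given the other states.

**Step 1.** The number $[\mathbf g,h]$ is the sum of $c_i(g_i)$, of $[\bar g_i,\pi_i]$, and of the number of cycles avoiding $X_i$. The last number and $\pi_i$ do not depend on $g_i$. Summing over the other states, we get

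$$
P(g_i=g,\ \pi_i=\pi)=q_i(g)\,s^{[\bar g,\pi]}\,w(\pi)
\tag{1.3}
$$

for some function $w$. Therefore $p_i(g)=q_i(g)\,(\Gamma_jw)(\bar g)$, where $2j=|Y_i|$.

By (1.2), all entries of $\Gamma_jw$ are within $d_i/c$ of $1$. The matrix $\Gamma_j$ sends the constant $1/Z_j$ to the constant $1$, and $j\le b$. By Lemma 1.1, $|w-1/Z_j|\le\mathrm{const}\cdot d_i$. Substituting into (1.3) gives

$$
\mathcal E_i\le C_1d_i,\qquad C_1=C_1(s,b,A).
$$

**Step 2.** Since $[\mathbf g,h]=\sum_ic_i(g_i)+\Lambda$, we have $P=s^\Lambda Q/\mathbb E_Qs^\Lambda$. By Jensen's inequality the relative entropy satisfies

$$
H(P|Q)=\log s\cdot\mathbb E_P\Lambda-\log\mathbb E_Qs^\Lambda\le|\log s|\,(\mathbb E_P\Lambda+\mathbb E_Q\Lambda).
$$

As $Q$ is a product measure, $\sum_iH(p_i|q_i)\le H(P|Q)$. Pinsker's inequality now gives

$$
\sum_id_i^2\le2|\log s|\,(\mathbb E_P\Lambda+\mathbb E_Q\Lambda).
$$

**Step 3.** Fix $K$. Each box meets at most $b$ cycles, so at most $bn/K$ cycles meet more than $K$ boxes.

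For a set $J$ of boxes, let $\Lambda_J$ be the number of cycles counted in $\Lambda$ that meet exactly the boxes of $J$. This number depends only on the states of those boxes. Each choice of these states has $P$-probability at least $c^{|J|}$. Hence $\mathbb E_Q\Lambda_J\le c^{-|J|}\mathbb E_P\Lambda_J$, and

$$
\mathbb E_Q\Lambda\le bn/K+c^{-K}\,\mathbb E_P\Lambda .
$$

**Step 4.** For $\eta>0$ we have $d_i\le\eta+d_i^2/\eta$. The three steps give

$$
\sum_i\mathcal E_i\le C_1\eta n+\frac{2C_1|\log s|}{\eta}\Bigl(\frac{bn}K+(1+c^{-K})\,\mathbb E_P\Lambda\Bigr).
$$

Choose first $\eta$ small and then $K$ large. $\square$

## 2. The local Ewens law

We return to the loop model. In case $(*)$ direct all vertical lines upwards. In case $(***)$ direct them upwards at even sites and downwards at odd sites. The loops follow these directions, so both cases belong to the oriented setting. Case $(**)$ belongs to the unoriented setting. Thus $\vartheta=\theta/\nu$.

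Distances and balls $B(o,R)$ refer to the graph metric. In case $(***)$ we use the sup-metric instead, so that balls are cubes.

Adding a link changes the number of loops by at most one. Put $\hat\theta=\max(\theta,\theta^{-1})$, and consider a subset of $E\times\mathbb R/\beta\mathbb Z$ of total length $v$. Given all links outside it,

$$
\mathbb P(\text{it has no link})\ge e^{-\hat\theta v},\qquad\mathbb E(\text{number of its links})\le\hat\theta v .
\tag{2.1}
$$

Let $o$ be a uniform random vertex, independent of the links. Passing to a subsequence, we assume that

$$
\text{the diameter of the loop through }(o,0)\text{ converges in law on }\{0,1,\dots,\infty\}.
\tag{2.2}
$$

Denote by $\rho$ the mass of the limit law at $\infty$. It is the density of long loops.

Fix $r>R\ge1$ and put $B=B(o,R)$. Cut the loops wherever they leave $B(o,r)$. The non-closed arcs inside $B(o,r)$ that meet $B\times\{0\}$ are called *strands*. Let $e$ pair the two ends of each strand. Let $\pi$ pair each end with the next end of a strand reached by continuing along the loop.

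Let $\mathcal F_r$ be generated by $o$ and by the links on the edges meeting $B(o,r)$. The strands and $e$ are determined by $\mathcal F_r$.

We first check that links in a thin slab can produce enough pairings.

**Lemma 2.1.** *Links on the edges of $B$ with times in $[0,\delta]$ induce a pairing of $B\times\{0,\delta\}$. In cases $(*)$ and $(**)$ every pairing arises. In case $(***)$, for any edge $xy$ of $B$, every pairing arises which joins $(x,0)$ to $(y,0)$ and $(x,\delta)$ to $(y,\delta)$.*

*Proof.* Since $B$ is connected, crosses generate all permutations. Permutations and one bar generate all unoriented pairings. This settles the first two cases.

In case $(***)$, start with a bar on $xy$ and call this edge vacant. A further bar on an adjacent edge $yz$ carries the line at $z$ to $x$, leaves the other lines in place, and makes $yz$ vacant. So the vacant edge can slide, and each slide is undone by the reverse slide.

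Let $v,w\notin\{x,y\}$ have a common neighbour $z$. A cube of dimension $d\ge3$ is 3-connected. Hence $z$ has a third neighbour $v'$, and the vacant edge can be slid to $zv'$ within $B\setminus\{v,w\}$. Slide it next to $zv$, $zw$, $zv'$, and then retrace the first part of the route. The net effect is the transposition of $v$ and $w$.

The cube stays connected when one vertex is removed. So these transpositions generate all parity-preserving permutations of $B\setminus\{x,y\}$. Together with one bar on an edge of $B\setminus\{x,y\}$, they generate all oriented pairings over this set. $\square$

**Theorem 2.2.** *Let $\beta,\theta>0$ be arbitrary, and assume (2.2). For every $R$,*

$$
\lim_{r\to\infty}\ \limsup_{N\to\infty}\ \mathbb E\,\bigl\|\operatorname{Law}(\pi\mid\mathcal F_r)-\operatorname{Ew}_\theta(\,\cdot\mid e)\bigr\|_1=0 .
$$

*Proof.* The argument has five steps.

**Step 1.** Denote the left-hand side, with an upper limit in $r$, by $\mathcal L(R)$. The strands for a smaller $R$ are among the strands for a larger one. By the consistency of (1.1), $\mathcal L(R)$ is nondecreasing. So it suffices to prove that $\mathcal L(R)\to0$ as $R\to\infty$.

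Fix $R$, an upper bound $b$ for the sizes of the $R$-balls, and $\delta\in(0,\beta)$. Choose a transcendental $s\in(0,\theta)$ and put $p=s/\theta$. Colour the loops independently, red with probability $p$ and blue otherwise. A red loop then has weight $s$ and a blue loop has weight $\theta-s$.

The *box* of a vertex $o$ is $B(o,R)\times[0,\delta]$. Call $o$ *ready* if no link joins its box to a vertex outside $B(o,R)$. In case $(***)$ require also that the endpoints of some edge of $B(o,R)$ touch no link outside the box. Call $o$ *active* if it is ready and all points of $X_o=B(o,R)\times\{0,\delta\}$ are red.

Let $\Omega_o$ be the event that $o$ is ready and its box contains no link. By (2.1),

$$
\mathbb P(\Omega_o^c)\le\hat\theta Db\,\delta+\eta_R,
\tag{2.3}
$$

where $\eta_R\to0$ as $R\to\infty$. The term $\eta_R$ is needed only in case $(***)$. There a large cube contains many well separated edges, and the endpoints of each touch no link with conditional probability at least $e^{-2D\beta\hat\theta}$.

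**Step 2.** Split $V$ into $M=M(r,D)$ classes, with vertices of one class at mutual distance greater than $2r+2$. Fix a class $U$. Let $\mathcal G$ record the active vertices of $U$, and all links and colours outside the interiors of their boxes.

Any choice of links inside these boxes is compatible with $\mathcal G$, because all paths entering the boxes are red. Each loop meeting one of the sets $X_o$ then has weight $s$. A loop lying strictly inside a box has weight $\theta$ after summing over its colour.

So, given $\mathcal G$, the pairings $g_o$ induced inside the active boxes form a network:

- The wires are the paths outside the active boxes.
- A wire starting in $X_o$ is short if it stays in $B(o,r)$. Its other end then lies in $X_o$ as well.
- The weight $a_o(g)$ is the Poisson integral of $\theta^{\#\text{inner loops}}$ over the configurations in the box that induce $g$. The states are the pairings of positive weight.

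There are finitely many isomorphism types of $R$-balls. Hence the weights lie in some interval $[A^{-1},A]$ that does not depend on $r$ or $N$.

To check (1.2), take a pairing of $Y_o$ and complete it to a pairing of $X_o$ by copying the short wires. By Lemma 2.1 the result is a state in cases $(*)$ and $(**)$. In case $(***)$, readiness provides an edge $xy$ with two vertical short wires. We join their four ends by a bar instead of copying them, and Lemma 2.1 applies again.

Proposition 1.3, averaged over $\mathcal G$ and summed over the classes, gives

$$
\frac1N\sum_{o\in V}\mathbb E\bigl[1_{\{o\text{ active}\}}\mathcal E_o\bigr]\le\varepsilon+\frac CN\sum_U\mathbb E\Lambda_U .
\tag{2.4}
$$

Here $C$ does not depend on $r$ or $N$.

**Step 3.** A loop counted in $\Lambda_U$ passes through $X_o$ for some $o\in U$ and leaves $B(o,r)$. Its diameter therefore exceeds $r-R$.

Fix $T>r$. The loops of diameter at most $T$ are counted by the points of the sets $X_o$ that they contain. A loop of diameter greater than $T$ uses at least $T$ links, and each link serves at most two loops. By (2.1) and invariance under time shifts,

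$$
\frac1N\sum_U\mathbb E\Lambda_U\le2b\,\mathbb P\bigl(r-R<\text{diameter of the loop through }(o,0)\le T\bigr)+\frac{M\hat\theta D\beta}{T}.
$$

Let $N\to\infty$, then $T\to\infty$, then $r\to\infty$. By (2.2) the right-hand side tends to zero. So the left-hand side of (2.4) tends to zero as $N\to\infty$ and then $r\to\infty$.

**Step 4.** We now remove the colours. Fix $o$, and let $\mathrm{Red}$ be the event that all loops through $B\times\{0\}$ are red. The event $\Omega_o\cap\mathrm{Red}$ says exactly that $o$ is active and its box has no link.

On this event $g_o$ is the vertical pairing, $\bar g_o=e$ and $\pi_o=\pi$. Moreover, the links generating $\mathcal F_r$ are then known from $\mathcal G$. Given $\mathcal G$ and all the states, the configuration inside the box has a law depending only on $g_o$.

Let $\varphi$ be an $\mathcal F_r$-measurable function on pairings with $|\varphi|\le1$. The preceding observations give

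$$
\Bigl|\mathbb E\Bigl[1_{\Omega_o\cap\mathrm{Red}}\Bigl(\varphi(\pi)-\sum_{\pi'}\varphi(\pi')\operatorname{Ew}_s(\pi'\mid e)\Bigr)\Bigr]\Bigr|\le\mathbb E\bigl[1_{\{o\text{ active}\}}\mathcal E_o\bigr].
\tag{2.5}
$$

Given all the links, $\mathrm{Red}$ has probability $p^{k+[e,\pi]}$. Here $k$ is the number of loops that meet $B\times\{0\}$ and stay in $B(o,r)$. It is $\mathcal F_r$-measurable, and $k+[e,\pi]\le b$.

Put $\mu=\operatorname{Law}(\pi\mid\mathcal F_r)$ and $\tilde\mu(\pi')=p^{k+[e,\pi']}\mu(\pi')$. The supremum of the left-hand side of (2.5) over $\varphi$ is

$$
\mathbb E\Bigl[1_{\Omega_o}\bigl\|\tilde\mu-\|\tilde\mu\|_1\operatorname{Ew}_s(\,\cdot\mid e)\bigr\|_1\Bigr].
$$

Dividing by $p^{k+[e,\pi']}$ turns $\tilde\mu$ into $\mu$, and it turns $\operatorname{Ew}_s$ into a multiple of $\operatorname{Ew}_\theta$. Normalizing that multiple at most doubles the error. Hence

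$$
\mathbb E\bigl[1_{\Omega_o}\|\mu-\operatorname{Ew}_\theta(\,\cdot\mid e)\|_1\bigr]\le2p^{-b}\,\mathbb E\bigl[1_{\{o\text{ active}\}}\mathcal E_o\bigr].
$$

**Step 5.** Average over $o$ and use Step 3 and (2.3). We obtain $\mathcal L(R)\le2\hat\theta Db\,\delta+2\eta_R$. Let $\delta\to0$ and then $R\to\infty$. $\square$

**Remark 2.3.** In the oriented cases, the wirings for growing $R$ form a consistent family of Ewens permutations. If the number of strands grows without bound, this family is a random virtual permutation. The $L^2$ space of wirings at infinity is then the space of $T_z$ with $|z|^2=\theta$. For $z\notin\mathbb Z$, its spectral decomposition is the one described by the matrix Whittaker kernel [B, Theorem 2.7].

## 3. Macroscopic loops

For a loop $\gamma$ put $\gamma_t=\{x:(x,t)\in\gamma\}$. The set $\gamma_0$ is cyclically ordered by the loop. Let $\mathbf y$ be the decreasing sequence of the numbers $|\gamma_0|/N$. Such sequences lie in the compact set

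$$
\Bigl\{y_1\ge y_2\ge\dots\ge0,\ \sum y_i\le1\Bigr\}
$$

with the product topology. Throughout, $m\mathbf X$ denotes a sequence $\mathbf X\sim PD(\vartheta)$ multiplied by an independent random variable $m\in[0,1]$.

Write $x\leftrightarrow x'$ if $(x,0)$ and $(x',0)$ lie on one loop. For $w:V\to\mathbb R$, let $w(S)=\sum_{x\in S}w(x)$ and

$$
\|w\|_*^2=\mathbb E\sum_\gamma w(\gamma_0)^2=\sum_{x,x'}w(x)w(x')\,\mathbb P(x\leftrightarrow x').
$$

Let $\Delta\ge0$ be the graph Laplacian and $W=1-\Delta/2D$. This is a symmetric stochastic matrix with $0\le W\le1$. Our *window* of order $n$ is the probability measure $f_n=W^n(o,\cdot)$, which is supported in $B(o,n)$. Let $\mathbf y^{(n)}$ be the decreasing sequence of the numbers $f_n(\gamma_0)$.

Pass to a subsequence along which (2.2) holds, each $\mathbf y^{(n)}$ converges in law, and the limits

$$
\alpha_j=\lim_N\frac1N\sum_{x,x'}W^j(x,x')\,\mathbb P(x\leftrightarrow x')
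$$

exist. The matrix $\mathbb P(x\leftrightarrow x')$ is positive semidefinite, so $\alpha_j$ decreases to a limit $\alpha_\infty$.

Take $R=n$ in Section 2. A *piece* is a strand, or a loop that meets $B\times\{0\}$ and stays in $B(o,r)$. For a piece $I$, write $I_0$ for its set of sites at time $0$. Set

$$
Q_n=\sup_{r>n}\ \limsup_N\ \mathbb E\sum_{\text{pieces }I}f_n(I_0)^2 .
$$

**Proposition 3.1.** *If $Q_n\to0$, then every limit point as $n\to\infty$ of the laws $\lim_N\operatorname{Law}(\mathbf y^{(n)})$ is the law of some $m\mathbf X$ with $\mathbb Em=\rho$.*

*Proof.* Sample $x_1,\dots,x_k$ independently from $f_n$. Let $\Pi$ be the partition of $\{1,\dots,k\}$ according to the loops through the points $(x_i,0)$. This is the partition obtained by sampling from $\mathbf y^{(n)}$.

Call $i$ *live* if $(x_i,0)$ lies on a strand. Given $\mathcal F_r$, the indices are live independently, with some probability $m_{n,r}$. Since $x_1$ is uniform on $V$, (2.2) gives $\mathbb Em_{n,r}\to\rho$ as $N\to\infty$ and then $r\to\infty$.

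Outside an event of asymptotic probability at most $k^2Q_n$, the points lie on distinct pieces. The indices that are not live are then singletons of $\Pi$. By Theorem 2.2, the live indices carry asymptotically an Ewens partition with parameter $\vartheta$, conditionally on $\mathcal F_r$ and on the points. So the law of $\Pi$ is, in total variation, within $k^2Q_n+o(1)$ of the law of the partition sampled from $m_{n,r}\mathbf X$.

By Kingman's theorem [Pi], the laws of sampled partitions determine the law of a ranked sequence, and the correspondence is a homeomorphism. The laws on $[0,1]$ with mean $\rho$ form a compact set. The claim follows. $\square$

It remains to exclude the possibility that one strand fills a positive fraction of a large window. For integer $\theta$ we use two consequences of positivity of the quantum Gibbs state.

**Lemma 3.2.** *Let $\theta\in\{2,3,\dots\}$ and $w:V\to\mathbb R$.*

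*(a) Let $a\ne a'$ and $w(a)=w(a')=0$. On the event $a\leftrightarrow a'$, let $J,J'$ be the two open arcs into which $a,a'$ divide their cycle $\gamma_0$. Then*

$$
\mathbb E\bigl[1_{a\leftrightarrow a'}\bigl(w(J)^2+w(J')^2\bigr)\bigr]\le\|w\|_*^2 .
$$

*(b) For $0\le t\le\beta$,*

$$
\mathbb E\sum_\gamma\bigl(w(\gamma_t)-w(\gamma_0)\bigr)^2\le C(\beta,\theta,D)\sum_xw(x)^2 .
$$

*Proof.* On $(\mathbb C^\theta)^{\otimes V}$ consider the real symmetric operator

$$
H=-\sum_{xy\in E}\bigl(uT_{xy}+(1-u)P_{xy}-1\bigr).
$$

Here $T$ exchanges the two factors and $P=\sum_{i,j}|ii\rangle\langle jj|$. Expand $e^{-tH}$ as a Poisson integral, as in [U]. Its entries are the expected numbers of labellings of the paths in $V\times[0,t]$ by $1,\dots,\theta$, with prescribed labels at the bottom and the top.

In particular, the diagonal of $K=e^{-\beta H}/\operatorname{tr}e^{-\beta H}$ is the law of the labels $\sigma$ at time $0$ when the loops are labelled uniformly and independently. Let $\chi(1)=1$, $\chi(2)=-1$, and $\chi=0$ on the other labels. Put $S(\sigma)=\sum_xw(x)\chi(\sigma_x)$. Then

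$$
\sum_\sigma K(\sigma,\sigma)S(\sigma)^2=\tfrac2\theta\|w\|_*^2 .
$$

(a) Suppose $\sigma_a,\sigma_{a'}\in\{1,2\}$, and let $\sigma'$ be obtained by exchanging the labels $1$ and $2$ at both sites. Then $S(\sigma')=S(\sigma)$. Since $K$ is positive semidefinite,

$$
K(\sigma,\sigma')\le\tfrac12\bigl(K(\sigma,\sigma)+K(\sigma',\sigma')\bigr).
$$

Summing over such $\sigma$ gives $\sum K(\sigma,\sigma')S(\sigma)^2\le\frac2\theta\|w\|_*^2$.

The sum on the left counts labellings that switch between $1$ and $2$ at $(a,0)$ and at $(a',0)$. This forces $a\leftrightarrow a'$, and it leaves two labellings of their loop instead of $\theta$. That loop contributes $\pm(w(J)-w(J'))$ to $S$. The other loops contribute independent centred terms. Hence

$$
\mathbb E\bigl[1_{a\leftrightarrow a'}(w(J)-w(J'))^2\bigr]\le\|w\|_*^2 .
$$

The same bound holds for $(w(J)+w(J'))^2$ by the definition of $\|w\|_*$. Average the two bounds.

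(b) Let $S_t$ be the value of $S$ on the labels at time $t$, and regard $S$ as a diagonal operator. The function

$$
\mathbb E\,S_0S_t=\operatorname{tr}\bigl(e^{-(\beta-t)H}Se^{-tH}S\bigr)/\operatorname{tr}e^{-\beta H}
$$

is a sum of exponentials with nonnegative coefficients, so it is convex. Thus $\mathbb E(S_t-S_0)^2$ is concave and vanishes at $t=0$. It is therefore at most $t$ times its derivative at $0$.

A link on $xy$ changes $S$ by at most $2(|w(x)|+|w(y)|)$. By (2.1), links occur at rate at most $\theta$ per edge. So the derivative is at most $8\theta D\sum_xw(x)^2$. Finally, $\mathbb E(S_t-S_0)^2$ equals $2/\theta$ times the left-hand side in (b). $\square$

We call the $G_N$ *expanders* if the second eigenvalue of $W$ is at most some fixed $\lambda<1$.

**Proposition 3.3.** *We have $Q_n\to0$ if the $G_N$ are expanders, and also if $\theta\in\{2,3,\dots\}$.*

*Proof.* Let $b_r$ bound the sizes of the $r$-balls. For a piece $I$, the set $I_0$ is an interval of its cycle $\gamma_0$ with at most $b_r$ sites.

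*Expanders.* Cut each gap between consecutive sites of each cycle independently with probability $1/(2b_r)$. Call the resulting sets fragments. Two sites of one piece stay in one fragment with probability at least $\frac12$. The fragment of a given site has mean size at most $4b_r$. Hence

$$
\mathbb E\sum_If_n(I_0)^2\le\frac2N\,\mathbb E\sum_{\text{fragments }F}\langle1_F,W^{2n}1_F\rangle\le2\lambda^{2n}+\frac{8b_r}N .
$$

*Integer $\theta$.* Fix $n$, $r$ and $\eta\in(0,1)$. For $n'>n$ put $g=f_{n'}$ and $w=f_n-g$. Then

$$
\lim_N\mathbb E\|w\|_*^2=\alpha_{2n}-2\alpha_{n+n'}+\alpha_{2n'}\le\alpha_{2n}-\alpha_\infty=:\varepsilon_n .
$$

The spectral theorem gives $\langle g,\Delta g\rangle\le D/n'$. So neighbouring values of $g$ differ by at most $(D/n')^{1/2}$. The graph is connected and $g$ has total mass one. Hence $\zeta=\max_{o,x}g(x)$ tends to zero as $N\to\infty$ and then $n'\to\infty$. We may assume that $(b_r+1)\zeta\le\eta/100$.

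Apply Lemma 3.2(a) after setting $w$ to zero at $a,a'$. This changes $\|w\|_*$ by at most $|w(a)|+|w(a')|$. Since $\sum_ag(a)w(a)^2\le2\zeta$, we obtain, for each $o$,

$$
\mathbb E\sum_{a\ne a'}g(a)g(a')\,1_{a\leftrightarrow a'}\bigl(w(J)^2+w(J')^2\bigr)\le3\|w\|_*^2+12\zeta .
\tag{3.1}
$$

Suppose that a piece $I$ of a loop $\gamma$ has $f_n(I_0)\ge\eta$. There are two possibilities.

The first is $|w(\gamma_0)|\ge\eta/2$. The probability that some loop satisfies this is at most $4\eta^{-2}\,\mathbb E\|w\|_*^2$.

Otherwise $g(\gamma_0)>\eta/2$, while $g(I_0)\le\eta/100$. We can then find disjoint intervals of $\gamma_0$ on the two sides of $I_0$ and adjacent to it, each of $g$-mass between $\eta/8$ and $\eta/6$. Take $a$ in one of them and $a'$ in the other. The arc between them that contains $I_0$ has $w$-mass at least $\eta/2$. So the random sum in (3.1) is at least $\eta^4/256$.

Use Markov's inequality, and let $N\to\infty$ and then $n'\to\infty$. The probability that such a piece exists is asymptotically at most $C\eta^{-4}\varepsilon_n$, with an absolute constant $C$. Since $\sum_If_n(I_0)^2\le\max_If_n(I_0)$, we get

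$$
Q_n\le\eta+C\eta^{-4}\varepsilon_n .
$$

Let $n\to\infty$ and then $\eta\to0$. $\square$

**Corollary 3.4.** *Let $\theta\in\{2,3,\dots\}$, or let the $G_N$ be expanders. Then the conclusion of Proposition 3.1 holds. If moreover*

$$
\lim_{n\to\infty}\ \limsup_{N\to\infty}\ \mathbb E\,\|f_n-1/N\|_*^2=0,
\tag{3.2}
$$

*then every limit point of the laws of $\mathbf y$ is the law of some $m\mathbf X$ with $\mathbb Em=\rho$.*

*Proof.* The first claim combines Propositions 3.1 and 3.3. Ranking does not increase $\ell^2$ distances, so $\mathbb E\|\mathbf y^{(n)}-\mathbf y\|_2^2\le\mathbb E\|f_n-1/N\|_*^2$. This gives the second claim. $\square$

On the torus we verify (3.2) by the infrared bound of [U, Section 5], which goes back to [DLS]. It states the following. Let $L$ be even, $\theta\in\{2,3,\dots\}$ and $0\le u\le\frac12$. For every nonzero wave vector $k$ of the torus,

$$
\sum_x\cos(k\cdot x)\int_0^\beta\mathbb P\bigl((0,0)\text{ and }(x,t)\text{ lie on one loop}\bigr)\,dt\le\frac{C}{\epsilon(k)},
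\tag{3.3}
$$

where $\epsilon(k)=2\sum_i(1-\cos k_i)$ and $C$ does not depend on $L$.

We can now state the main result.

**Theorem 3.5.** *Let $\beta>0$, and assume one of the following:*

*(i) $G_N=(\mathbb Z/L\mathbb Z)^d$ with $d\ge3$ and $L$ even, $\theta\in\{2,3,\dots\}$, and $0\le u\le\frac12$;*

*(ii) the $G_N$ are expanders of bounded degree, $\theta>0$, and $0<u\le1$.*

*Then every limit in law of the ranked loop sizes $|\gamma_0|/N$ has the form $m\mathbf X$, where $\mathbf X\sim PD(\vartheta)$ is independent of $m\in[0,1]$. Moreover,*

$$
\lim_{K\to\infty}\ \limsup_{N\to\infty}\ \mathbb E\sum_\gamma\frac{|\gamma_0|}N\,1\{K\le|\gamma_0|\le N/K\}=0 .
\tag{3.4}
$$

*In case (i), the ranked vertical lengths of the loops, divided by $\beta N$, have the same limits.*

*In case (ii), if $\theta=1$ and the graphs converge locally, then the whole sequence converges. In that case $m$ is the probability that the loop through the root of the limit graph is infinite.*

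*Proof.* Put $w=f_n-1/N$. In case (ii),

$$
\mathbb E\|w\|_*^2\le\frac1N\,\mathbb E\sum_\gamma\lambda^{2n}|\gamma_0|=\lambda^{2n},
$$

which gives (3.2).

In case (i), take $D=2d$ and put $\bar w(\gamma)=\beta^{-1}\int_0^\beta w(\gamma_t)\,dt$. The Fourier transform of $w$ vanishes at $k=0$ and has modulus $(1-\epsilon(k)/4d)^n$ elsewhere. By Lemma 3.2(b), Parseval's identity and (3.3),

$$
\|w\|_*^2\le2\,\mathbb E\sum_\gamma\bar w(\gamma)^2+C\sum_xw(x)^2\le\frac{C'}N\sum_{k\ne0}\Bigl(1-\frac{\epsilon(k)}{4d}\Bigr)^{2n}\Bigl(\frac1{\epsilon(k)}+1\Bigr).
$$

As $L\to\infty$ the right-hand side tends to an integral, which is finite because $d\ge3$. The integral tends to zero as $n\to\infty$, by dominated convergence. So (3.2) holds in this case too.

Any convergent subsequence has a further subsequence of the kind fixed at the start of this section. Corollary 3.4 therefore gives the first claim.

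Along such a subsequence, the lower limit of the expected mass of the loops with $|\gamma_0|>N/K$ is at least $\mathbb Em-o(1)$ as $K\to\infty$. A loop with many sites has large diameter. So the upper limit of the expected mass of the loops with $|\gamma_0|\ge K$ is at most $\rho+o(1)$. Since $\mathbb Em=\rho$, (3.4) holds along the subsequence. If (3.4) failed for the whole sequence, a diagonal choice would produce such a subsequence along which it fails.

The claim on vertical lengths is Lemma 3.2(b) with the constant function $1/N$.

Finally let $\theta=1$. The links are then independent. The fraction of sites on loops of diameter greater than $r$ is an average of bounded variables with bounded range of dependence, so it concentrates at its mean. Every macroscopic loop is counted in this fraction. Hence $m\le\rho$ almost surely, and $\mathbb Em=\rho$ gives $m=\rho$. Local convergence identifies $\rho$ with the stated probability. $\square$

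**Remark 3.6.** The theorem has content exactly when $\rho>0$. In case (i) this is known for large $\beta$ when $\theta=2$, $u\in\{0,\frac12\}$ and $d\ge3$ [DLS], [KLS]. It is also known for large $\beta$ and any $\theta$ when $d$ is large enough [U]. Thus the macroscopic loops of the three-dimensional Heisenberg antiferromagnet have relative lengths $PD(2)$, and those of the XY model have relative lengths $PD(1)$.

Case (ii) includes the interchange process on random regular graphs. Its cycle lengths converge to $\rho\cdot PD(1)$, where $\rho$ is the probability of an infinite cycle on the regular tree. See [A] and [H] for the positivity of $\rho$.

**Remark 3.7.** For the Heisenberg ferromagnet on the torus, the first part of Corollary 3.4 gives the law $PD(2)$ in large windows, with no further assumption. The global law would follow from (3.2), which involves only the two-point function. We have not proved (3.2) in that case.
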